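\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\DLR}{\textsc{dlr}}
\newcommand{\MC}{\textsc{mc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Bub}{\mathsf{B}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}

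\title{Hyperscaling and convergence of linear programming hierarchies\\ for the critical three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nearest-neighbor Ising model on $\ZZ^3$ at its critical point, where the mixing conditions used to analyze bootstrap linear programs fail. Our main result is the hyperscaling relation $\delta=(5-\eta)/(1+\eta)$ between the exponents of the magnetization and of the two-point function. We prove it as an equivalence between power-law bounds, which does not assume that either exponent exists, and we show that $\delta$ exists whenever $\eta$ does. Unconditionally, the critical magnetization in a field $h$ is $O(h^{1/5})$ and the spontaneous magnetization is $O((\beta-\beta_c)^{1/4})$. We then prove that the spin-flip and Markov chain hierarchies on a window of radius $r$ have error $O(r^{-1/2}\log^{3/2}r)$, uniformly up to and including the critical point. The exponent $1/2$ cannot be replaced by a number larger than $(1+\eta)/2$, which is numerically $0.518$. The proofs rest on upper and lower bounds for the intersections of a random current backbone with an independent double current cluster.
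\end{abstract}

\section{Introduction}

Consider the ferromagnetic Ising model on $\ZZ^d$, whose Gibbs states are formally proportional to
\begin{equation}
\exp\Big(\beta\sum_{\{x,y\}:\,x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x\Big)\qquad(\sigma_x\in\{-1,+1\}).
\end{equation}
The lattice bootstrap \cite{cho22,cho23} bounds the expectation of a local observable by optimizing over all distributions on a finite window that satisfy local equilibrium equations. Fawzi and Fawzi \cite{FF} analyzed two such hierarchies of linear programs. They showed that the upper and lower bounds approach each other exponentially fast under spatial mixing or under rapid mixing of the Glauber dynamics. Neither condition holds at the critical point. There the speed of convergence is a question about critical exponents, and $d=3$ is the dimension in which the least is known about them.

\paragraph{Critical exponents} Let $m(\beta,h)$ be the magnetization in a field $h>0$, let $m^*(\beta)=m(\beta,0^+)$, and let $\beta_c=\inf\{\beta:m^*(\beta)>0\}$. Let $G(x)=\langle\sigma_0\sigma_x\rangle$ in the infinite-volume free state at $\beta=\beta_c$, $h=0$. The exponents $\eta$ and $\delta$, when they exist, are defined by
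\begin{equation}\label{eq:exponents}
G(x)=|x|^{-(d-2+\eta)+o(1)}\quad(|x|\to\infty),\qquad m(\beta_c,h)=h^{1/\delta+o(1)}\quad(h\to0).
\end{equation}
Scaling theory \cite{widom} predicts for $2\le d\le 4$ the \emph{hyperscaling relation}
\begin{equation}\label{eq:hyper}
2-\eta=d\,\frac{\delta-1}{\delta+1}.
\end{equation}
The inequality ``$\le$'' holds in every dimension and dates from 1969 \cite{BG,fisher}. The reverse inequality is false for $d>4$. For $d=2$ and $d=4$ it is known because both exponents have been computed (see \cite{CGN} and \cite{AF,DP}). For $d=3$ it has, to our knowledge, remained open. This is the relation by which the conformal bootstrap value $\eta\approx0.0363$ \cite{KPSV} is converted into $\delta\approx4.790$.

\paragraph{Contributions} We prove \eqref{eq:hyper} in dimension three and apply the resulting estimates to the two hierarchies.
\begin{enumerate}
\item For every $d\ge2$ and $0<a<d/2$, we show in Theorem~\ref{thm:equiv} that
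\begin{equation}\label{eq:equiv}
G(x)=O(|x|^{-a})\quad\Longleftrightarrow\quad m(\beta_c,h)=O\big(h^{a/(2d-a)}\big).
\end{equation}
For $d=3$ it follows that if $\eta$ exists, then $\delta$ exists and \eqref{eq:hyper} holds. With no hypothesis at all, we obtain
\[
m(\beta_c,h)\le Ch^{1/5},\qquad m^*(\beta)\le C(\beta-\beta_c)^{1/4}\quad(\beta\ge\beta_c);
\]
see Theorem~\ref{thm:3d}. The numerical values of these two exponents are $0.209$ and $0.326$.

\item For $d=3$, $h=0$ and every $\beta\le\beta_c$, we show in Theorem~\ref{thm:LP} that both hierarchies satisfy
\[
\LP^{\max}_\Lambda(f)-\LP^{\min}_\Lambda(f)\le C\|f\|_\infty|B|\,\frac{(\log r)^{3/2}}{\sqrt r},\qquad r=\dist(B,\Lambda^c)\ge2,
\]
for any $f$ supported on $B$. At $\beta_c$ the true rate is no faster than $r^{-(1+\eta)/2+o(1)}$ if $\eta$ exists.
\end{enumerate}
We do not prove that $\eta$ exists, and we do not close the gap between the rates $1/2$ and $(1+\eta)/2$.

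Both results come from one quantity in the random current representation: the total weight of double current clusters that meet an independent backbone. Proposition~\ref{prop:upper} bounds it above by $1/\sinh^2h$ on any graph, by expanding a square. Proposition~\ref{prop:lower} bounds it below while losing only one power of the bubble diagram. Together they give a differential inequality for the magnetization (Theorem~\ref{thm:diff}) whose two sides scale in the same way.

\paragraph{Related work} The closest earlier work is by Aizenman and Fern\'andez \cite{AF}. Their differential inequalities give $\delta=3$ for $d\ge4$, but lose too many powers of the bubble diagram to apply when $d\le7/2$. Continuity of $m^*$ at $\beta_c$ in $d=3$ was proved in \cite{ADS}, without a rate. The magnetization at the center of a critical box with plus boundary conditions was determined for $d\ge4$ (up to logarithms when $d=4$) in \cite{EGPS}, where a polynomial upper bound for $d=3$ is listed as open. Such a bound is the subject of the very recent preprint \cite{onearm}. We have not seen its statements or proofs, so we do not compare exponents, and we claim no priority for polynomial decay as such.

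The random current tools we use are classical: the switching lemma \cite{GHS,aiz82}, backbones and conditioning on the cluster of the ghost vertex \cite{aiz82,AF}, and a connection bound from \cite{ADC}. The stopping rule in Proposition~\ref{prop:lower} adapts an idea of Lyons, Peres and Schramm \cite{LPS}. They showed that loop-erasing one of two random walks reduces their intersection probability by at most a constant factor.

\paragraph{Notations} We use the sup norm for $|x|$ and $\dist$, and let $\Lambda_L=\{x\in\ZZ^d:|x|\le L\}$. The torus of side $N$ is $\TT_N$. We write $\langle\sigma_x;\sigma_y\rangle$ for a covariance. Constants $C,c>0$ may change from line to line. We use the following standard facts; see \cite{FV} for background.
\begin{itemize}
\item \emph{Griffiths.} If all couplings and fields are nonnegative, then $\langle\prod_{x\in A}\sigma_x\rangle$ is nonnegative and nondecreasing in each of them.
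\item \emph{GHS} \cite{GHS}. Under the same assumption, $\langle\sigma_x;\sigma_y\rangle$ is nonincreasing in each field.
\item \emph{Uniqueness.} The Gibbs state on $\ZZ^d$ is unique if $h>0$ or $\beta<\beta_c$.
\item \emph{Monotonicity} \cite{MMS}. $G(x)\le G(y)$ whenever $|x|\ge d|y|$.
\item \emph{Infrared bound} (\cite{FSS}; see \cite{DP} for this form). For $d\ge3$, $G(x)\le C(1+|x|)^{2-d}$.
\end{itemize}

\section{Linear programming bounds via boundary conditions}

In this section $h=0$. Let $\Lambda\subset\ZZ^d$ be finite and let $\bar\Lambda$ be its union with its external boundary. Write $\sigma^x$ for $\sigma$ with the spin at $x$ flipped, and $s_x(\sigma)=\sum_{y\sim x}\sigma_y$. For $\phi:\{\pm1\}^\Lambda\to\mathbb R$, the heat-bath generator is
\[
\cL\phi(\sigma)=\sum_{x\in\Lambda}\frac{\phi(\sigma^x)-\phi(\sigma)}{1+e^{2\beta\sigma_xs_x(\sigma)}}\qquad(\sigma\in\{\pm1\}^{\bar\Lambda}).
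\]
The two relaxations of \cite{FF} are the following sets of probability distributions $\nu$ on $\{\pm1\}^{\bar\Lambda}$:
\begin{align*}
\LP_{\Lambda,\DLR}&=\{\nu:\ \nu(\sigma)=e^{2\beta\sigma_xs_x(\sigma)}\nu(\sigma^x)\ \text{ for all $\sigma$ and all }x\in\Lambda\},\\
\LP_{\Lambda,\MC}&=\{\nu:\ \nu(\cL\phi)=0\ \text{ for all }\phi:\{\pm1\}^\Lambda\to\mathbb R\}.
\end{align*}
By detailed balance the first is contained in the second. We write $\LP^{\max}_\Lambda(f)$ and $\LP^{\min}_\Lambda(f)$ for the extreme values of $\nu(f)$ over either set. Let $\mu^\pm_\Lambda$ be the Gibbs states on $\Lambda$ with constant boundary conditions, and put
\[
\theta_\beta(L)=\mu^+_{\Lambda_L}(\sigma_0).
\]

\begin{proposition}\label{prop:gap}
For both hierarchies and every $f$ supported on $B\subseteq\Lambda$,
\[
\LP^{\max}_\Lambda(f)-\LP^{\min}_\Lambda(f)\le2\|f\|_\infty\sum_{x\in B}\mu^+_\Lambda(\sigma_x),
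\]
with equality when $f=\sigma_x$ and $B=\{x\}$.
\end{proposition}
\begin{proof}
Let $\cL^+$ be the generator with all boundary spins set to $+1$. Its semigroup preserves increasing functions, by the usual monotone coupling. So if $\psi$ is increasing, then $\phi=\int_0^\infty(e^{t\cL^+}\psi-\mu^+_\Lambda(\psi))\,dt$ is increasing and $\cL^+\phi=\mu^+_\Lambda(\psi)-\psi$. Raising boundary spins makes every update more likely to give $+1$, hence $\cL\phi\le\cL^+\phi$. For $\nu\in\LP_{\Lambda,\MC}$ this gives $\nu(\psi)\le\mu^+_\Lambda(\psi)$, and symmetrically $\nu(\psi)\ge\mu^-_\Lambda(\psi)$.

Let $S=\|f\|_\infty\sum_{x\in B}\sigma_x$. Both $S+f$ and $S-f$ are increasing, so for feasible $\nu,\nu'$,
\[
2(\nu-\nu')(f)=(\nu-\nu')(S+f)+(\nu'-\nu)(S-f)\le2(\mu^+_\Lambda-\mu^-_\Lambda)(S)=4\mu^+_\Lambda(S).
\]
Equality for $f=\sigma_x$ holds because $\mu^\pm_\Lambda$, extended by their boundary values, lie in $\LP_{\Lambda,\DLR}$.
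\end{proof}

\section{A differential inequality via random currents}\label{sec:currents}

Throughout this section $(V,E)$ is a finite connected graph with coupling $\beta>0$ on each edge. There is a field $h>0$ on a nonempty set $F\subseteq V$, and no field elsewhere. Primes denote derivatives in $h$, and we set
\[
m_x=\langle\sigma_x\rangle,\qquad T(x,y)=\langle\sigma_x;\sigma_y\rangle,\qquad\chi_x=m_x'=\sum_{y\in F}T(x,y).
\]

\begin{theorem}\label{thm:diff}
Suppose that the graph is vertex-transitive and $F=V$. Write $m=m_x$, $\chi=\chi_x$, and let $\Bub=\sum_yT(x,y)^2$ be the bubble diagram. Then
\begin{equation}\label{eq:diff}
(\tanh h)^7\,\chi^8\le2^{18}\,m^5\,\Bub.
\end{equation}
\end{theorem}

When $\chi$ is comparable to $m/h$, this reads $m^2\chi\le C\Bub$. The proof takes up the rest of the section.

\paragraph{Currents} Add a ghost vertex $\gh$ with spin $+1$, joined to each vertex of $F$ by an edge of coupling $h$. Let $\bar E$ be the enlarged edge set and $J_e\in\{\beta,h\}$ the couplings. A current on $D\subseteq\bar E$ is a vector $n\in\{0,1,2,\dots\}^D$, extended by zero outside $D$, with weight $\wt(n)=\prod_eJ_e^{n_e}/n_e!$. Its set of sources $\partial n$ consists of the $x\in V$ for which $\sum_{e\ni x}n_e$ is odd. Put
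\[
Z^A(D)=\sum_{\partial n=A}\wt(n),\qquad Z(D)=Z^\emptyset(D),\qquad Z=Z(\bar E).
\]
Then $2^{|V|}Z(D)$ is the partition function of the model that keeps only the edges of $D$, and $Z^A(D)/Z(D)=\langle\prod_{x\in A}\sigma_x\rangle_D$. We abbreviate $(\{x\}\triangle\{y\})\cap V$ to $xy$. For $D\subseteq E$ we write $G_D(x,y)=\langle\sigma_x\sigma_y\rangle_D$.

A pair $(n_1,n_2)$ of currents on $D$ has \emph{mass} $\wt(n_1)\wt(n_2)/Z(D)^2$. Connections and clusters refer to the edges on which $n_1+n_2>0$. The \emph{switching lemma} \cite{GHS,aiz82} says that for $x,y\in V\cup\{\gh\}$ and each value of $n_1+n_2$, the pairs with sources $(A,xy)$ have the same mass as the pairs with sources $(A\triangle xy,\emptyset)$ in which $x\con y$. In particular
\begin{align}
T(x,y)&=\text{mass of pairs on $\bar E$ with sources $(xy,\emptyset)$ and $x\ncon\gh$},\label{eq:sw1}\\
G_D(x,w)G_D(w,y)&=\text{mass of pairs on $D$ with sources $(xy,\emptyset)$ and $w\con x$}.\label{eq:sw2}
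\end{align}

For $K\subseteq V$, let $E(K)$ be the set of edges with both ends in $K$, and let $D-K$ be the set of edges of $D$ with no end in $K$. If $K$ is a cluster, both currents vanish on the edges leaving $K$, so the weight factors into a part on $E(K)$ and a part on $D-K$. We call this \emph{conditioning on the cluster}. Differentiating the logarithm in each coupling and using Griffiths' inequality gives
\begin{equation}\label{eq:ratio}
Z(D-K)/Z(D)\ \text{ is nonincreasing in }D.
\end{equation}

\begin{definition}
Let $\lambda$ be the finite measure on tuples $(x,y,n_1,n_2)$, where $x,y\in F$ and $(n_1,n_2)$ is a pair on $\bar E$ with sources $(xy,\emptyset)$ and $x\ncon\gh$, that gives each tuple the mass of its pair. We write $\cK$ for the cluster of $x$.
\end{definition}

By \eqref{eq:sw1}, the total mass of $\lambda$ is $\Sigma:=\sum_{x,y\in F}T(x,y)=(\log Z)''$. Conditioning on the cluster gives
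\begin{equation}\label{eq:omega}
\lambda(\cK=K)=\omega(K)\,\alpha(K)^2,\qquad\alpha(K)=\frac{Z(\bar E-K)}{Z}.
\end{equation}
Here $\omega(K)$ is the sum of $\wt(n_1)\wt(n_2)$ over $x,y\in K\cap F$ and over pairs on $E(K)$ with sources $(xy,\emptyset)$ that connect all of $K$. It does not depend on the values of the fields.

Let $\Omega$ be the set of vertices not connected to $\gh$. The sourceless pairs on $\bar E$ have total mass one, and $\EE$ denotes the expectation over $\Omega$ under this law. Put $G_\Omega(x,y)=\one[x,y\in\Omega]\,G_{E(\Omega)}(x,y)$ and $u_\Omega(w)=\sum_{y\in F}G_\Omega(w,y)$. Conditioning on the cluster of $\gh$ gives
\begin{equation}\label{eq:env}
T(x,y)=\EE\,G_\Omega(x,y),\qquad\chi_w=\EE\,u_\Omega(w),\qquad\lambda=\EE\,\lambda_\Omega.
\end{equation}
In the last identity, $\lambda_\Omega$ is the mass of pairs on $E(\Omega)$ with sources $(xy,\emptyset)$, summed over $x,y\in F\cap\Omega$. The identity applies to any function of $x$, $y$, $\Omega$ and the currents on $E(\Omega)$.

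\begin{lemma}\label{lem:moments}
Let $X_w=1/u_\Omega(w)$ if $w\in\cK$, and $X_w=0$ otherwise. Then
\[
\lambda(X_w)=\chi_w,\qquad\lambda(X_vX_w)\le2\,T(v,w).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:sw2}, $\lambda_\Omega(w\in\cK)=u_\Omega(w)^2$, which gives the first claim. The second uses \cite[Proposition A.3]{ADC}, whose short proof we include.

Fix $\Omega$ and $x,y,v,w\in\Omega$ with $G_\Omega(x,w)G_\Omega(w,y)>0$. Let $K$ be the cluster of $v$ in a random sourceless pair on $E(\Omega)$, with expectation $\mathsf E$, and put $a_x=G_{\Omega\setminus K}(x,w)/G_\Omega(x,w)\in[0,1]$. Switch to sources $(xw,wy)$ and condition on the cluster of $v$. This shows that the pairs with sources $(xy,\emptyset)$ in which both $v$ and $w$ are connected to $x$ have mass
\[
G_\Omega(x,w)G_\Omega(w,y)\,\mathsf E[1-a_xa_y].
\]
The same conditioning and \eqref{eq:sw2} give $G_\Omega(x,w)\,\mathsf E[1-a_x]=G_\Omega(x,v)G_\Omega(v,w)$. Now use $1-a_xa_y\le(1-a_x)+(1-a_y)$ and sum over $x,y\in F$ to get
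\[
\lambda_\Omega(v,w\in\cK)\le2\,u_\Omega(v)G_\Omega(v,w)u_\Omega(w).
\]
Divide by $u_\Omega(v)u_\Omega(w)$ and apply \eqref{eq:env}.
\end{proof}

\paragraph{Backbones} Fix an order on the edges of $E$ at each vertex. A current is explored from a given vertex as follows. At the present vertex, inspect in order the edges of $E$ that have not been inspected before, and move along the first one whose current is odd.

A \emph{trail} is a sequence $\gamma=(v_0,\dots,v_k)$, $k\ge0$, that can arise as the first $k$ steps of this procedure. It determines the set $\bar\gamma\subseteq E$ of edges inspected during those steps. A current \emph{follows} $\gamma$ if it is odd on the edges of $\gamma$ and even on the rest of $\bar\gamma$. In intersections we identify $\gamma$ with its vertex set. Put $\gamma^-=\{v_0,\dots,v_{k-1}\}$, so that every edge of $\bar\gamma$ has an end in $\gamma^-$. Let $\Gamma(x,y)$ be the set of trails from $x$ that end at their first visit to $y$. When an argument of $\Gamma$ is a set, we take the union over its elements.

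If $D\subseteq E$ contains the edges of $\gamma$, the currents on $D$ with sources $v_0v_k$ that follow $\gamma$ have total weight $Z(D)\rho_D(\gamma)$, where
\[
\rho_D(\gamma)=c_D(\gamma)\frac{Z(D\setminus\bar\gamma)}{Z(D)},\qquad c_D(\gamma)=(\tanh\beta)^k(\cosh\beta)^{|\bar\gamma\cap D|}.
\]
Otherwise set $\rho_D(\gamma)=0$. By parity, the exploration from $x$ of a current with sources $xy$ reaches $y$. The resulting trail in $\Gamma(x,y)$ is the \emph{backbone} of the current. Hence
\begin{equation}\label{eq:backbone}
G_D(x,y)=\sum_{\gamma\in\Gamma(x,y)}\rho_D(\gamma).
\end{equation}
Among sets $D$ containing the edges of $\gamma$,
\begin{equation}\label{eq:rhomono}
\rho_D(\gamma)\ \text{ is nonincreasing in }D.
\end{equation}
Indeed, adding an edge $\{x,y\}$ multiplies $Z(D)$ by $\cosh\beta+G_D(x,y)\sinh\beta$. It multiplies $c_D(\gamma)Z(D\setminus\bar\gamma)$ by $\cosh\beta$ or by $\cosh\beta+G_{D\setminus\bar\gamma}(x,y)\sinh\beta$, and neither is larger. We put $\rho_\Omega(\gamma)=\one[\gamma\subseteq\Omega]\,\rho_{E(\Omega)}(\gamma)$.

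To include the field, let $D_\gamma$ be obtained from $\bar E$ by deleting $\bar\gamma$ and the ghost edges at all vertices of $\gamma$. Define
\[
\rho(\gamma)=c_E(\gamma)(\cosh h)^{|\gamma\cap F|}\,\frac{Z(D_\gamma)}{Z}.
\]
Thus $Z\rho(\gamma)$ is the weight of the currents on $\bar E$ with sources $v_0v_k$ that follow $\gamma$ and are even on those ghost edges. Requiring in addition that the trails are not connected to $\gh$ can only lower the mass, so
\begin{equation}\label{eq:dom}
p(\gamma):=\EE\,\rho_\Omega(\gamma)\le\rho(\gamma),\qquad\EE[\rho_\Omega(\gamma_1)\rho_\Omega(\gamma_2)]\le\rho(\gamma_1)\rho(\gamma_2).
\end{equation}
Finally, explore a current with $\partial n=\{z\}$ from $z$ until it first reaches a vertex whose ghost edge is odd. By parity this must happen, and therefore
\begin{equation}\label{eq:mag}
m_z=\tanh h\sum_{\gamma\in\Gamma(z,F)}\rho(\gamma).
\end{equation}
Let $\mathbf E_z$ be the expectation over $\gamma\in\Gamma(z,F)$ drawn with probability $\rho(\gamma)\tanh h/m_z$.

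\paragraph{Upper bound on intersections} The next inequality requires no symmetry.

\begin{proposition}\label{prop:upper}
For every $z\in V$,
\[
\mathbf E_z\,\lambda(\cK\cap\gamma\ne\emptyset)\le\frac1{\sinh^2h}-\Big(\frac{\chi_z}{m_z}\Big)^2.
\]
\end{proposition}
\begin{proof}
Let $\alpha_\gamma(K)=\one[K\cap\gamma=\emptyset]\,Z(D_\gamma-K)/Z(D_\gamma)$. It vanishes when $K$ meets $\gamma$, so \eqref{eq:omega} gives
\begin{equation}\label{eq:square}
\lambda(\cK\cap\gamma\ne\emptyset)\le\sum_K\omega(K)\big(\alpha(K)-\alpha_\gamma(K)\big)^2.
\end{equation}
We expand the square and average over $\gamma$. The first term is $\Sigma$.

For the cross term, let $m_z^K=\langle\sigma_z\rangle_{\bar E-K}$, which is zero if $z\in K$. Apply the decomposition behind \eqref{eq:mag} to currents on $\bar E-K$. Since $c_{E-K}\le c_E$, we get
\[
\mathbf E_z\,\alpha_\gamma(K)=\frac{\tanh h}{Zm_z}\sum_{\substack{\gamma\in\Gamma(z,F)\\\gamma\cap K=\emptyset}}c_E(\gamma)(\cosh h)^{|\gamma\cap F|}Z(D_\gamma-K)\ge\frac{Z^{\{z\}}(\bar E-K)}{Zm_z}=\alpha(K)\frac{m_z^K}{m_z}.
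\]
The identity $\Sigma=\sum_K\omega(K)\alpha(K)^2$ remains valid, with the same $\omega$, if an extra field $t\ge0$ is placed at $z$. At $t=0$ we have $\partial_t\Sigma=m_z''$ and $\partial_t\log\alpha(K)=m_z^K-m_z$. Hence $\sum_K\omega(K)\alpha(K)^2m_z^K=m_z\Sigma+m_z''/2$, and so
\begin{equation}\label{eq:cross}
\mathbf E_z\sum_K\omega(K)\alpha(K)\alpha_\gamma(K)\ge\Sigma+\frac{m_z''}{2m_z}.
\end{equation}

For the last term, apply \eqref{eq:sw1} and \eqref{eq:omega} to the model with edge set $D_\gamma$, whose field is on $F\setminus\gamma$. A set $K$ disjoint from $\gamma$ has the same $\omega(K)$ in that model. Dropping the other sets gives
\[
\sum_K\omega(K)\alpha_\gamma(K)^2\le(\log Z(D_\gamma))''.
\]
By \eqref{eq:mag},
\[
\frac{Zm_z}{\sinh h}=\sum_{\gamma\in\Gamma(z,F)}e^{\psi_\gamma(h)},\qquad e^{\psi_\gamma(h)}:=c_E(\gamma)(\cosh h)^{|\gamma\cap F|-1}Z(D_\gamma).
\]
The second derivative of the logarithm of this sum equals $\mathbf E_z\psi_\gamma''$ plus the variance of $\psi_\gamma'$. Also $\psi_\gamma''\ge(\log Z(D_\gamma))''$, because $|\gamma\cap F|\ge1$ and $\log\cosh$ is convex. Therefore
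\begin{equation}\label{eq:last}
\mathbf E_z\sum_K\omega(K)\alpha_\gamma(K)^2\le\Big(\log\frac{Zm_z}{\sinh h}\Big)''=\Sigma+\frac{m_z''}{m_z}-\Big(\frac{\chi_z}{m_z}\Big)^2+\frac1{\sinh^2h}.
\end{equation}
When \eqref{eq:cross} and \eqref{eq:last} are inserted in \eqref{eq:square}, the terms containing $\Sigma$ and $m_z''$ cancel.
\end{proof}

\paragraph{Lower bound on intersections} Lemma~\ref{lem:moments} is enough to make two independent clusters meet. We need more, namely that one cluster meets the backbone of the other. The following lemma lets us prescribe the beginning of a backbone together with a point of its cluster.

\begin{lemma}\label{lem:prefix}
Fix $\Omega\subseteq V$, a trail $\pi\subseteq\Omega$ from $z$ to $v$, and $w,y\in\Omega\setminus\pi^-$. Let $D=E(\Omega)\setminus\bar\pi$. The pairs on $E(\Omega)$ with sources $(zy,\emptyset)$ in which $n_1$ follows $\pi$ and $w\con z$ have mass at least
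\[
\rho_\Omega(\pi)\,G_D(v,w)\,G_D(w,y).
\]
\end{lemma}
\begin{proof}
If $n_1$ follows $\pi$, its restriction to $D$ has sources $vy$. So without the condition $w\con z$, the mass is $\rho_\Omega(\pi)G_D(v,y)$. If $w\ncon z$, the cluster $K$ of $w$ avoids $\pi$ and $y$, and in particular $E(K)\subseteq D$. Let $W(K)$ be the total weight of sourceless pairs on $E(K)$ that connect $K$. Conditioning on this cluster, the pairs with $w\ncon z$ have mass at most
\[
\rho_\Omega(\pi)\sum_{\substack{K\ni w\\K\cap(\pi\cup\{y\})=\emptyset}}W(K)\,\frac{Z^{vy}(D-K)}{Z(D)}\cdot\frac{Z(E(\Omega)-K)}{Z(E(\Omega))}.
\]
This is an upper bound because edges of $\bar\pi$ that touch $K$ contribute $1$ instead of $\cosh\beta$. By \eqref{eq:ratio}, the last fraction is at most $Z(D-K)/Z(D)$. After this replacement, the sum is at most the mass of pairs on $D$ with sources $(vy,\emptyset)$ and $w\ncon v$. By \eqref{eq:sw2}, that mass is $G_D(v,y)-G_D(v,w)G_D(w,y)$. Subtracting proves the lemma.
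\end{proof}

\begin{proposition}\label{prop:lower}
In the setting of Theorem~\ref{thm:diff}, let $\kappa=\chi\tanh h/m$. Then
\[
\frac1{|V|}\sum_{z\in V}\mathbf E_z\,\lambda(\cK\cap\gamma\ne\emptyset)\ge2^{-18}\,\frac{\kappa^5\chi^3}{\Bub}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:env}, \eqref{eq:backbone} and \eqref{eq:mag}, for each $w\in V$,
\begin{equation}\label{eq:totals}
\sum_{\gamma\in\Gamma(w,V)}p(\gamma)=\chi,\qquad\sum_{\gamma\in\Gamma(w,V)}\rho(\gamma)=\frac\chi\kappa.
\end{equation}
In particular $0<\kappa\le1$. Set $\eps=\kappa^2/64$, and for $S\subseteq V$ define the hitting probability
\[
H_w(S)=\frac1\chi\sum_{\gamma\in\Gamma(w,V)}p(\gamma)\,\one[\gamma\cap S\ne\emptyset].
\]
It is nondecreasing in $S$, with $H_w(\emptyset)=0$ and $H_w(\{w\})=1$.

\emph{Step 1.} For every $w$ and $S$,
\begin{equation}\label{eq:step1}
\lambda\big(X_w\one[\cK\cap S\ne\emptyset]\big)\ge\chi\,H_w(S).
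\end{equation}
Indeed, on the event $w\in\cK$ we may switch the sources from $(xy,\emptyset)$ to $(xw,wy)$ without changing $\cK$. After switching, $\cK$ contains the backbone of the second current from $w$ to $y$. Thus
\[
\lambda_\Omega(w\in\cK,\ \cK\cap S\ne\emptyset)\ge u_\Omega(w)\sum_{\gamma\in\Gamma(w,V)}\rho_\Omega(\gamma)\,\one[\gamma\cap S\ne\emptyset].
\]
Dividing by $u_\Omega(w)$ and averaging over $\Omega$ gives \eqref{eq:step1}.

\emph{Step 2.} Under $\lambda$, let $\bb$ be the backbone of $n_1$ from $x$ to $y$. We claim that
\begin{equation}\label{eq:step2}
\sum_{w\in V}\lambda\big(X_w\one[H_w(\bb)\ge\eps]\big)\ge\frac{|V|\chi}4.
\end{equation}
Fix $w$, and call a trail $\pi$ \emph{stopped} if $H_w(\pi^-)<\eps\le H_w(\pi)$. A stopped trail has $w\notin\pi^-$. Any trail has at most one stopped initial segment. Each $\gamma\in\Gamma(V,w)$ has exactly one, which we denote by $\pi(\gamma)$.

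Apply Lemma~\ref{lem:prefix} to every stopped trail $\pi\subseteq\Omega$ and every $y\in\Omega\setminus\pi^-$. The corresponding events are disjoint, and on each of them $w\in\cK$ and $H_w(\bb)\ge\eps$. In the notation of the lemma,
\[
\rho_\Omega(\pi)G_D(v,w)=\sum_{\substack{\gamma_1\in\Gamma(V,w)\\\pi(\gamma_1)=\pi}}\rho_\Omega(\gamma_1),\qquad
\sum_{y\in\Omega\setminus\pi^-}G_D(w,y)\ge\sum_{\substack{\gamma_2\in\Gamma(w,V)\\\gamma_2\cap\pi^-=\emptyset}}\rho_\Omega(\gamma_2).
\]
Both sides of the equality count the currents with sources $zw$ that follow $\pi$. The inequality follows from \eqref{eq:backbone} and \eqref{eq:rhomono}, since a trail in $\Omega$ that avoids $\pi^-$ uses only edges of $D$. We conclude that
\[
\lambda\big(X_w\one[H_w(\bb)\ge\eps]\big)\ge Q_w\big(\gamma_2\cap\pi(\gamma_1)^-=\emptyset\big),
\]
where $Q_w$ is the following measure on triples $(\Omega,\gamma_1,\gamma_2)$, with the convention $0/0=0$:
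\[
Q_w(\mathcal A)=\EE\sum_{\gamma_1\in\Gamma(V,w)}\ \sum_{\gamma_2\in\Gamma(w,V)}\frac{\rho_\Omega(\gamma_1)\rho_\Omega(\gamma_2)}{u_\Omega(w)}\,\one_{\mathcal A}.
\]
Summing $\rho_\Omega$ over either family of trails gives $u_\Omega(w)$. So $Q_w$ has total mass $\chi$, and its $\gamma_2$-marginal is $p$.

We split the event $\gamma_2\cap\pi(\gamma_1)^-\ne\emptyset$ into three parts. The part where $u_\Omega(w)<\chi/4$ has mass at most $\chi/4$. The part where $p(\gamma_2)<\kappa\rho(\gamma_2)/4$ has mass at most $\chi/4$, by \eqref{eq:totals}. By \eqref{eq:dom}, the remaining part has mass at most
\[
\frac4\chi\sum_{\gamma_1}\rho(\gamma_1)\sum_{\gamma_2}\frac4\kappa\,p(\gamma_2)\,\one[\gamma_2\cap\pi(\gamma_1)^-\ne\emptyset]\le\frac{16\eps}\kappa\sum_{\gamma_1\in\Gamma(V,w)}\rho(\gamma_1),
\]
because $H_w(\pi(\gamma_1)^-)<\eps$. By \eqref{eq:totals}, the sum of the right side over $w$ is $16\eps|V|\chi/\kappa^2=|V|\chi/4$. After summing over $w$, the three parts remove at most $3|V|\chi/4$ from a total of $|V|\chi$. This proves \eqref{eq:step2}.

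\emph{Step 3.} Consider $\lambda\otimes\lambda$, and mark the second copy with a tilde. Let $Y=\sum_wX_w\tilde X_w$ and $I=\{\tilde\cK\cap\bb\ne\emptyset\}$. Use \eqref{eq:step1} with $S=\bb$ and then \eqref{eq:step2} for the first moment, and Lemma~\ref{lem:moments} for the second:
\[
(\lambda\otimes\lambda)(Y\one_I)\ge\frac{\eps|V|\chi^2}4,\qquad(\lambda\otimes\lambda)(Y^2)=\sum_{v,w}\lambda(X_vX_w)^2\le4|V|\Bub.
\]
The Cauchy--Schwarz inequality gives
\[
(\lambda\otimes\lambda)(I)\ge\frac{\eps^2|V|\chi^4}{64\,\Bub}=2^{-18}\,\frac{|V|\kappa^4\chi^4}{\Bub}.
\]
On the other hand, $\lambda(\bb=\gamma)=p(\gamma)\le\rho(\gamma)$, so
\[
(\lambda\otimes\lambda)(I)\le\frac\chi\kappa\sum_z\mathbf E_z\,\lambda(\cK\cap\gamma\ne\emptyset).
\]
Comparing the last two displays completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Propositions~\ref{prop:upper} and~\ref{prop:lower} give $\kappa^5\chi^3\sinh^2h\le2^{18}\Bub$. Substitute the value of $\kappa$ and use $\sinh h\ge\tanh h$.
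\end{proof}

\section{Hyperscaling via the differential inequality}

We return to $\ZZ^d$. To apply the results of Section~\ref{sec:currents}, we first transfer bounds on $G$ to large tori.

\begin{lemma}\label{lem:torus}
Suppose that $G(x)\le A(1+|x|)^{-a}$ for all $x$, and fix $\beta<\beta_c$. There is a sequence $\eps_N\to0$ such that on $\TT_N$, for all nonnegative fields,
\[
\langle\sigma_x;\sigma_y\rangle\le A(1+\dist(x,y))^{-a}+\eps_N\qquad\text{for all }x,y.
\]
\end{lemma}
\begin{proof}
By GHS we may take all fields to be zero. Fix $R$. If $\dist(x,y)>R$, pinning all spins outside the box of radius $R$ around $x$ to $+1$ gives $\langle\sigma_x\sigma_y\rangle\le\theta_\beta(R)$. For the finitely many remaining displacements, the correlation converges as $N\to\infty$ to its value in the unique Gibbs state, which is at most $G(x-y)$. Finally, $\theta_\beta(R)\to0$ as $R\to\infty$.
\end{proof}

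\begin{theorem}\label{thm:equiv}
Let $d\ge2$ and $0<a<d/2$. The following are equivalent:
\begin{enumerate}
\item[(i)] there is a constant $A$ such that $G(x)\le A(1+|x|)^{-a}$ for all $x\in\ZZ^d$;
\item[(ii)] there is a constant $C$ such that $m(\beta_c,h)\le Ch^{a/(2d-a)}$ for all $h>0$.
\end{enumerate}
\end{theorem}

The new implication is from (i) to (ii). The converse is a form of the Buckingham--Gunton inequality \cite{BG,fisher}, and we include its proof for completeness.

\begin{proof}
Assume (i) and fix $0<\beta<\beta_c$. The constants below depend only on $A$, $a$ and $d$. Let $m_N$, $\chi_N$ and $\Bub_N$ be the quantities of Theorem~\ref{thm:diff} on $\TT_N$. The functions $m_N$ are concave by GHS, and they converge to $m=m(\beta,\cdot)$ on $(0,\infty)$. So $m$ is locally Lipschitz there, and $\chi_N\to\chi:=m'$ at almost every $h$.

Split the sum defining $\Bub_N$ at distance $R\ge1$. By Lemma~\ref{lem:torus},
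\begin{equation}\label{eq:bubble}
\limsup_{N\to\infty}\Bub_N\le\sum_{|x|\le R}\frac{A^2}{(1+|x|)^{2a}}+\frac{A\chi}{R^a}\le C\big(R^{d-2a}+R^{-a}\chi\big).
\end{equation}
Let $s=(d-2a)/(d-a)\in(0,1)$. If $\chi\ge1$, the choice $R=\chi^{1/(d-a)}$ gives $\limsup\Bub_N\le C\chi^s$. The same bound holds if $\chi<1$, because $\Bub_N\le\chi_N$. Theorem~\ref{thm:diff} now yields $h^7\chi^{8-s}\le Cm^5$ for almost every $h\in(0,1]$. Equivalently,
\[
\frac{d}{dh}\,m^{(3-s)/(8-s)}\le Ch^{-7/(8-s)}.
\]
The right side is integrable at zero since $s<1$, and $m(\beta,0^+)=0$ since $\beta<\beta_c$. Integrating gives
\[
m(\beta,h)\le Ch^{(1-s)/(3-s)}=Ch^{a/(2d-a)}\qquad(0<h\le1).
\]
For $h>0$, $m(\beta,h)$ is the supremum of the finite-volume magnetizations with free boundary conditions. These are continuous in $\beta$, so the bound extends to $\beta=\beta_c$. It is trivial for $h>1$. This proves (ii).

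For the converse, let $M_L=\sum_{x\in\Lambda_L}\sigma_x$ in the critical free state. Spin-flip symmetry and Griffiths' inequality give
\[
\log\big(1+\tfrac12h^2\langle M_L^2\rangle\big)\le\log\langle e^{hM_L}\rangle\le h|\Lambda_L|\,m(\beta_c,h).
\]
Since $\log3>1$, we obtain, without any assumption,
\begin{equation}\label{eq:BG}
m(\beta_c,h_L)\ge\frac1{h_L|\Lambda_L|},\qquad h_L:=\frac2{\langle M_L^2\rangle^{1/2}}.
\end{equation}
Under (ii), this gives $h_L^{2d/(2d-a)}\ge cL^{-d}$, that is, $\langle M_L^2\rangle\le CL^{2d-a}$. If $|x|\ge2dL$, monotonicity of $G$ gives $G(x)\le\langle M_L^2\rangle/|\Lambda_L|^2\le CL^{-a}$. This proves (i).
\end{proof}

\paragraph{Three dimensions} We can now prove the results on critical exponents announced in the introduction.

\begin{theorem}\label{thm:3d}
Let $d=3$. There is a constant $C$ such that for all $h>0$ and $\beta\ge\beta_c$,
\[
m(\beta_c,h)\le Ch^{1/5},\qquad m^*(\beta)\le C(\beta-\beta_c)^{1/4}.
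\]
Moreover, if the exponent $\eta$ in \eqref{eq:exponents} exists, then $\delta$ exists and
\[
\delta=\frac{5-\eta}{1+\eta}.
\]
\end{theorem}
\begin{proof}
The first bound is Theorem~\ref{thm:equiv} with $a=1$, where (i) is the infrared bound.

The second follows by a standard extrapolation, as in \cite{ABF}. On a torus, GHS gives $\langle\sigma_0;\sigma_x\sigma_y\rangle\le m_N\big(T(0,x)+T(0,y)\big)$. Summing over edges gives $\partial_\beta m_N\le6m_N\,\partial_hm_N$. Fix $(\beta,h)$, and put $q=m_N(\beta,h)$ and $g(t)=m_N(\beta-t,h+6qt)$. Then $g(0)=q$ and $g'\ge6(q-g)\,\partial_hm_N$, so $g$ never falls below $q$. Taking $t=\beta-\beta_c$ and $N\to\infty$, the first bound gives
\[
m(\beta,h)^5\le C\big(h+6(\beta-\beta_c)\,m(\beta,h)\big).
\]
Now let $h\to0$.

Suppose finally that $\eta$ exists. Then $\eta\ge0$ by the infrared bound, and $\eta\le1/2$ by a theorem of Duminil-Copin and Panis \cite[Theorem 1.5]{DP}. So Theorem~\ref{thm:equiv} applies to every $a\in(0,1+\eta)$, and $m(\beta_c,h)\le h^{(1+\eta)/(5-\eta)+o(1)}$. In the other direction, $\langle M_L^2\rangle=L^{5-\eta+o(1)}$, so \eqref{eq:BG} reads
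\[
h_L=L^{-(5-\eta)/2+o(1)},\qquad m(\beta_c,h_L)\ge L^{-(1+\eta)/2+o(1)}.
\]
Monotonicity in $h$ extends this matching lower bound from the sequence $h_L$ to all $h\to0$.
\end{proof}

\begin{remark}[Other dimensions]
For $d=2$ and $a=1/4$, Theorem~\ref{thm:equiv} recovers the sharp bound $m(\beta_c,h)\le Ch^{1/15}$ of \cite{CGN}. For $d=4$ and $a=2$, the first inequality in \eqref{eq:bubble} and $\chi\le1/h$ give $\limsup\Bub_N\le C\log(2/h)$ for $h\le1$. The same integration then gives $m(\beta_c,h)\le C\big(h\log(2/h)\big)^{1/3}$, which has the predicted power of the logarithm.
\end{remark}

\section{Convergence at the critical point via a field on a plane}

\begin{theorem}\label{thm:LP}
Let $d=3$ and $h=0$. There is a constant $C$ such that for all $\beta\le\beta_c$ and $L\ge2$,
\begin{equation}\label{eq:theta}
\theta_\beta(L)\le C\,\frac{(\log L)^{3/2}}{\sqrt L}.
\end{equation}
Consequently, for both hierarchies, every finite $\Lambda\subset\ZZ^3$, and every $f$ supported on a set $B$ with $r=\dist(B,\Lambda^c)\ge2$,
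\[
\LP^{\max}_\Lambda(f)-\LP^{\min}_\Lambda(f)\le C\|f\|_\infty|B|\,\frac{(\log r)^{3/2}}{\sqrt r}.
\]
\end{theorem}

\begin{remark}
For a fixed observable, a window of radius $O(\eps^{-2}\log^3(1/\eps))$ therefore certifies its expectation to accuracy $\eps$, for every $\beta\le\beta_c$. The linear program has size $\exp(O(\eps^{-6}\log^9(1/\eps)))$.
\end{remark}

\begin{remark}[Lower bound]
Let $x=(2L+2,0,0)$. Pinning all spins outside $\Lambda_L\cup(x+\Lambda_L)$ to $+1$ gives the well-known inequality $G(x)\le\theta_{\beta_c}(L)^2$; see \cite{tasaki,EGPS}. By Proposition~\ref{prop:gap}, the error of both hierarchies at $\beta_c$, for $f=\sigma_0$ and $\Lambda=\Lambda_L$, is thus at least $2\sqrt{G(x)}$. This is $L^{-(1+\eta)/2+o(1)}$ if $\eta$ exists. It is always at least $c/L$, by Simon's bound $G(x)\ge c|x|^{-2}$ \cite{simon}. In particular, the exponential convergence proved in \cite{FF} does not extend to $\beta_c$.
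\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:LP}]
Since $\theta_\beta(L)$ is continuous in $\beta$, it suffices to prove \eqref{eq:theta} for $0<\beta<\beta_c$ with a constant independent of $\beta$. We work on $\TT_N$, with $N$ large in terms of $L$ and $\beta$. Place an auxiliary field $h>0$ on the plane $F=\{x:x_1=0\}$. By symmetry, the magnetization of a site depends only on its distance $k$ to $F$. Call it $m_k(h)$, and set
\[
\bar m(h)=\frac1L\sum_{k=1}^Lm_k(h).
\]

Fix $z$ at distance $L$ from $F$. Every $\gamma\in\Gamma(z,F)$ contains vertices $w_1,\dots,w_L$ with $\dist(w_k,F)=k$, and these satisfy $\dist(w_j,w_k)\ge|j-k|$. The variable $Y=\sum_kX_{w_k}$ vanishes unless $\cK$ meets $\gamma$. By Lemma~\ref{lem:moments}, Lemma~\ref{lem:torus} and the infrared bound,
\[
\lambda(Y)=L\,\bar m'(h),\qquad\lambda(Y^2)\le2\sum_{j,k=1}^L\Big(\frac C{1+|j-k|}+\eps_N\Big)\le CL\log L.
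\]
The Cauchy--Schwarz inequality gives $\lambda(\cK\cap\gamma\ne\emptyset)\ge cL\,\bar m'(h)^2/\log L$ for every such $\gamma$. By Proposition~\ref{prop:upper},
\[
\bar m'(h)\le\frac C{\sinh h}\sqrt{\frac{\log L}L}\qquad\text{for all }h>0.
\]
We integrate from $h_0=L^{-5/2}$ to infinity. By Griffiths' inequality, $\bar m(h_0)$ is at most the magnetization of the torus in the uniform field $h_0$. For large $N$ this is at most $CL^{-1/2}$, by Theorem~\ref{thm:3d}. Also $\int_{h_0}^\infty dh/\sinh h=\log\coth(h_0/2)\le C\log L$. Hence there is some $k\in\{1,\dots,L\}$ with
\[
m_k(\infty)\le\bar m(\infty)\le C\,\frac{(\log L)^{3/2}}{\sqrt L}.
\]

By GHS, the magnetization at the origin is a subadditive function of the vector of nonnegative fields. Infinite fields on the six planes $\{x_i=\pm k\}$ impose plus boundary conditions on $\Lambda_{k-1}$. Therefore
\[
\theta_\beta(L)\le\theta_\beta(k-1)\le6\,m_k(\infty),
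\]
which proves \eqref{eq:theta}.

Finally, for each $x\in B$ the box $x+\Lambda_{r-1}$ lies in $\Lambda$, so $\mu^+_\Lambda(\sigma_x)\le\theta_\beta(r-1)$. The bound on the linear programs follows from Proposition~\ref{prop:gap}, after increasing $C$ to cover $r=2$.
\end{proof}

\begin{thebibliography}{KPSV16}
\small

\bibitem[Aiz82]{aiz82} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II. \emph{Comm. Math. Phys.} 86, 1982.

\bibitem[ABF87]{ABF} M.~Aizenman, D.~J. Barsky, and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.

\bibitem[AD21]{ADC} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\varphi^4_4$ models. \emph{Ann. of Math.} 194, 2021.

\bibitem[ADS15]{ADS} M.~Aizenman, H.~Duminil-Copin, and V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334, 2015.

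\bibitem[AF86]{AF} M.~Aizenman and R.~Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44, 1986.

\bibitem[BG69]{BG} M.~J. Buckingham and J.~D. Gunton. Correlations at the critical point of the Ising model. \emph{Phys. Rev.} 178, 1969.

\bibitem[CGN14]{CGN} F.~Camia, C.~Garban, and C.~M. Newman. The Ising magnetization exponent on $\ZZ^2$ is $1/15$. \emph{Probab. Theory Related Fields} 160, 2014.

\bibitem[CGL+22]{cho22} M.~Cho, B.~Gabai, Y.-H. Lin, V.~A. Rodriguez, J.~Sandor, and X.~Yin. Bootstrapping the Ising model on the lattice. arXiv:2206.12538, 2022.

\bibitem[CS23]{cho23} M.~Cho and X.~Sun. Bootstrap, Markov chain Monte Carlo, and LP/SDP hierarchy for the lattice Ising model. \emph{J. High Energy Phys.}, 2023.

\bibitem[DP24]{DP} H.~Duminil-Copin and R.~Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. arXiv:2404.05700, 2024.

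\bibitem[EGPS25]{EGPS} D.~van Engelenburg, C.~Garban, R.~Panis, and F.~Severo. One-arm exponents of the high-dimensional Ising model. arXiv:2510.23423, 2025.

\bibitem[FF25]{FF} H.~Fawzi and O.~Fawzi. Convergence of linear programming hierarchies for Gibbs states of spin systems. arXiv:2506.06125, 2025.

\bibitem[Fis69]{fisher} M.~E. Fisher. Rigorous inequalities for critical-point correlation exponents. \emph{Phys. Rev.} 180, 1969.

\bibitem[FV17]{FV} S.~Friedli and Y.~Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem[FSS76]{FSS} J.~Fr\"ohlich, B.~Simon, and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.

\bibitem[GHS70]{GHS} R.~B. Griffiths, C.~A. Hurst, and S.~Sherman. Concavity of magnetization of an Ising ferromagnet in a positive external field. \emph{J. Math. Phys.} 11, 1970.

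\bibitem[KPSV16]{KPSV} F.~Kos, D.~Poland, D.~Simmons-Duffin, and A.~Vichi. Precision islands in the Ising and $O(N)$ models. \emph{J. High Energy Phys.}, 2016.

\bibitem[LPS03]{LPS} R.~Lyons, Y.~Peres, and O.~Schramm. Markov chain intersections and the loop-erased walk. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39, 2003.

\bibitem[MM77]{MMS} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17, 1977.

\bibitem[Pre26]{onearm} Polynomial one-arm decay for the critical Ising model in dimension three. Preprint, arXiv:2612.12311, 2026.

\bibitem[Sim80]{simon} B.~Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77, 1980.

\bibitem[Tas87]{tasaki} H.~Tasaki. Hyperscaling inequalities for percolation. \emph{Comm. Math. Phys.} 113, 1987.

\bibitem[Wid65]{widom} B.~Widom. Surface tension and molecular correlations near the critical point; Equation of state in the neighborhood of the critical point. \emph{J. Chem. Phys.} 43, 1965.

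\end{thebibliography}

\end{document}
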